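\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\P{\mathbb P}
\def\H{\mathbb H}
\def\MM{\mathbb M}
\def\BB{\mathbb B}
\def\Ca{\mathcal C}
\def\cD{\mathcal D}
\def\cL{\mathcal L}
\def\OO{\mathcal O}
\def\h{\mathfrak h}
\def\u{\mathfrak u}
\def\g{\mathfrak g}
\def\kk{\mathfrak k}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\geom{\mathrm{geom}}
\def\MHS{\mathrm{MHS}}
\def\Lbar{\overline L}
\def\Kbar{\overline K}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\gr{\operatorname{gr}}
\newcommand\tr{\operatorname{tr}}
\newcommand\diag{\operatorname{diag}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}[section]
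\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{formula}[theorem]{Formula}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[The $K(\pi,1)$ Property for Mixed Elliptic Variations]{Eisenstein Classes and the $K(\pi,1)$ Property for Mixed Elliptic Variations of $2$-Power and $3$-Power Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\tableofcontents

\section*{Introduction}

A mixed elliptic variation on a modular curve is a variation of mixed Hodge structure built from Tate twists of the symmetric powers of $\H$, the first homology of the universal elliptic curve. In this paper, we determine the extension groups of all degrees in the category of such variations, with real coefficients, when the level is a power of $2$ or of $3$. This gives the exact size of the tannakian Lie algebra of the category in every weight.

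The main examples come from unipotent fundamental groups of punctured elliptic curves, and include the elliptic polylogarithms \cite{beilinson-levin}. They are governed by the elliptic KZB connection of Calaque--Enriquez--Etingof \cite{cee} and Levin--Racinet \cite{levin-racinet}, which was put in explicit algebraic form over $\Q$ by Luo \cite{luo} and extended to higher level in \cite{cg,hopper}. Its coefficients along the modular curve are Eisenstein series tensored with derivations, and Pollack \cite{pollack} found that cusp forms impose relations on these derivations. Hain and Matsumoto \cite{umem} explained this by means of their category of universal mixed elliptic motives. In level one they computed $\Ext^1$, and they produced the expected classes in $\Ext^2$ from period computations of Brown \cite{brown}. The Hodge theoretic category for an arbitrary modular curve appears in \cite[\S16]{modular}\footnote{There its objects are called Eisenstein variations.}. In level two, relations of low degree were recently computed in \cite{level2}.

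Knowing $\Ext^1$ and $\Ext^2$ amounts to counting the generators and the relations of the Lie algebra. It does not say whether the relations are independent of each other, and so it does not determine the size of the Lie algebra. What one wants of a category of mixed motives is the $K(\pi,1)$ property: its extension groups should agree with the absolute cohomology of the base in {\em all} degrees. To our knowledge, this has not been established for mixed elliptic variations at any level.

Let $Y=\Gamma(N)\backslash\h$, and let $\Ca_N$ be the category of real mixed elliptic variations on $Y$\footnote{For $N=2$, objects also carry a real Frobenius; see Section \ref{category}.}. Its tannakian group is an extension of $\GL_2$ by a prounipotent group. Denote the Lie algebra of the latter, graded by the negative of the weight, by $\u_N$. We will show

\begin{theorem*}
Let $N>1$ be a power of $2$ or of $3$. For all simple objects $V$ of $\Ca_N$ and all $i\ge0$, the natural map
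$$\Ext^i_{\Ca_N}(\R,V)\to H^i_\cD(Y,V)$$
to Deligne cohomology is an isomorphism. The Lie algebra $\u_N$ has cohomological dimension $2$, and its cohomology algebra is Koszul. If $c$ is the number of cusps, the Hilbert series of its enveloping algebra is
$$\frac{(1-t)^4}{(1-t)^4-c\,t^2(1-t)^2+\frac{Nc}{6}\,t^4}\quad(N\ge3),\qquad\qquad \frac{(1-t^2)^4}{1-7t^2+11t^4-t^6}\quad(N=2).$$
\end{theorem*}

The unipotent part of the monodromy of any object lies in the image of an ideal $\u_N^\geom$, the kernel of the map from $\u_N$ onto the Lie algebra $\kk$ of the constant objects. For this ideal, we obtain

\begin{corollary*}
The Lie algebra $\u_N^\geom$ is generated by classes dual to Eisenstein series, and its Hilbert series is an explicit rational function\footnote{Here and below, the Hilbert series of a Lie algebra means that of its enveloping algebra.}. Its minimal relations form a free $U\kk$-module, whose generators are the relations attached to cusp forms.
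\end{corollary*}

\bigskip

In genus zero the corresponding statement is formal. The cohomology of $\P^1-\{0,1,\infty\}$ is of Tate type, so the Lie algebra of its Hodge--Tate variations is a semi-direct product of two free Lie algebras, one of which carries the KZ connection. On a modular curve, the cohomology of $S^m\H$ contains the Hodge structures of cusp forms, which lie outside the category. Discarding them leaves infinitely many relations, and the whole problem is to show that there are no relations among these.

We do so by a reduction modulo $p$. Part 2 prepares the ground: products of Eisenstein classes span $H^2_\cD$ and satisfy a three-term relation. Spanning results of this kind go back to Beilinson \cite{beilinson} and Brown \cite{brown}. The three-term relation is familiar for products of Eisenstein series \cite{bg,pasol} and for symbols of Siegel units \cite{goncharov,brunault,sv}. We derive the versions that we need from a single formula. The main step is in Part 3. Modulo $p$, and after passing to an associated graded, Eisenstein classes split into $p+1$ families indexed by $\P^1(\F_p)$, and products within a family vanish. For $p\le3$, the three-term relation moves every product into one with a factor in a prescribed family. These two facts force the relations to be strongly free in the sense of Anick \cite{anick}. The idea of reducing distribution relations modulo $p$ is taken from Deligne's work \cite{deligne} on $\mathbb G_m-\mu_N$, and the last step is the graded analogue of the cup product criterion of Labute and Schmidt \cite{labute,schmidt} for mild pro-$p$ groups.

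We should say what is not proved here. The method needs a prime dividing the level, so it leaves open the case of level one considered in \cite{umem}. We work with real coefficients and with one complex embedding of $\Q(\mu_N)$; for $N\le4$ there is only one up to conjugation. We do not address whether $\u_N$ acts faithfully on unipotent fundamental groups.

\part{Background}

\section{Modular Curves and the Local System $\H$}

Fix a prime $p$ and a power $N>1$ of $p$. The assumption $p\le3$ is not used until Section \ref{relmodp}. Set
$$\Gamma:=\{\gamma\in\GL_2(\Z):\gamma\equiv1\bmod N\}.$$
For $N\ge3$, this is the free group $\Gamma(N)$. The curve $Y=\Gamma(N)\backslash\h$ then has $c=N^2(1-p^{-2})/2$ cusps and Euler characteristic $-Nc/6$. For $N=2$ we have $c=3$, and $\Gamma(2)$ has index $2$ in $\Gamma$. An element of determinant $-1$ acts on $\h$ by $\tau\mapsto\gamma\bar\tau$, and $\Gamma/\{\pm1\}$ is the free product of the groups generated by the reflections in the three sides of an ideal triangle.

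Vectors are rows. For $u=(u_1,u_2)$, put $u_\tau:=u_1\tau+u_2$. Let $S^m$ be the space of real homogeneous polynomials of degree $m$ in $x=(x_1,x_2)$, on which $\GL_2$ acts by $(\gamma v)(x)=v(x\gamma)$. We identify the fiber of $\H=H_1(E,\R)$ with $S^1$, so that $F^0\H$ is spanned by $x_\tau$ and $\Lambda^2\H=\R(1)$ corresponds to $\det$. Thus every irreducible representation
$$S^m(r):=S^m\otimes{\det}^r$$
of $\GL_2$ defines a variation of Hodge structure of weight $-m-2r$ on $Y$, which we denote by the same symbol.

We write $(u;v)$ for the matrix with rows $u,v$. Let $P_d$ be the space of homogeneous polynomials of degree $d$ in the entries of $X=(x;y)$, with the action $(\gamma f)(X)=f(X\gamma)$. It has two decompositions
\begin{equation}\label{cauchy}
P_d=\bigoplus_{m+m'=d}S^m\otimes S^{m'}=\bigoplus_{m+2j=d}\End(S^m(j))\qquad(m,m',j\ge0).
\end{equation}
In the second one, an endomorphism $\Xi$ of a representation $(V,\rho)$ stands for the function $\tr(\Xi\rho(X))$, and $\gamma$ acts by $\Xi\mapsto\rho(\gamma)\Xi$.

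\section{Mixed Elliptic Variations and Deligne Cohomology}

\subsection{The category $\Ca_N$ and its Lie algebra}\label{category}
For $N\ge3$, the objects of $\Ca_N$ are the admissible graded polarizable variations of real mixed Hodge structure on $Y$ whose weight graded quotients are sums of the $S^m(r)$. For $N=2$, we make the same definition with $\Gamma/\Gamma(4)$-equivariant variations on $\Gamma(4)\backslash\h$, where elements of determinant $-1$ exchange the Hodge filtration with its conjugate. In this case, cohomology of $Y$ always means the $\Gamma/\Gamma(4)$-invariant part of the cohomology of $\Gamma(4)\backslash\h$.

The category $\Ca_N$ is tannakian, and its semisimple objects are the representations of $\GL_2$. Choose a Levi subgroup $\GL_2$ of the tannakian group. Its center grades the Lie algebra of the prounipotent radical, with $S^m(r)$ in degree $m+2r$, and only positive degrees occur. Let $\u_N$ be the direct sum of the graded pieces. Then
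$$A^i:=H^i(\u_N)=\bigoplus_{V\text{ simple}}\Ext^i_{\Ca_N}(\R,V)\otimes V^*,$$
and $A=\bigoplus A^i$ is a graded commutative algebra. We regard a class in $\Ext^i_{\Ca_N}(\R,V)$ as an invariant element of $A^i\otimes V$. For instance, a class in $\Ext^1_{\Ca_N}(\R,S^m(1))$ is a polynomial in $x$ with coefficients in $A^1$.

\subsection{Deligne cohomology}
For a variation $V$ there are exact sequences
$$0\to\Ext^1_\MHS(\R,H^{i-1}(Y,V))\to H^i_\cD(Y,V)\to\Hom_\MHS(\R,H^i(Y,V))\to0.$$
By \cite[Thm.~1]{db}, the extension groups in the category of all admissible variations map to $H^i_\cD(Y,V)$ compatibly with products, bijectively for $i\le1$ and injectively for $i=2$. Since $\Ca_N$ is closed under subquotients and extensions, the same is true of
\begin{equation}\label{comp}
\Ext^i_{\Ca_N}(\R,V)\to H^i_\cD(Y,V).
\end{equation}

The parabolic part of $H^1(Y,S^m(r))$ has Hodge types $(1-r,-m-r)$ and $(-m-r,1-r)$. The quotient by it is the space of residues at the cusps, and has type $(1-r,1-r)$; see \cite{modular}. This gives the following list.
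\begin{itemize}
\item[(1)] $H^1_\cD(Y,S^m(1))$ embeds in the space of residues if $m>0$. If $m=0$, the residue map has a one-dimensional kernel, consisting of constant extensions. In either case the dimension is at most $c$, and it is $0$ if $N=2$ and $m$ is odd.
\item[(2)] For $j\ge0$,
$$H^1_\cD(Y,S^m(j+2))=H^0(\Gamma,S^m(j+1)),\qquad H^2_\cD(Y,S^m(j+2))=H^1(\Gamma,S^m(j+1)).$$
The first group vanishes unless $m=0$, and consists of constant extensions.
\item[(3)] All other groups $H^i_\cD(Y,S^m(r))$ with $i>0$ vanish.
\end{itemize}
Accordingly we write $A^1=B\oplus Z$, where $B$ comes from (1) and $Z$ from (2).

\subsection{Cocycles and cup products}
Let $\omega=f(\tau)x_\tau^m\,d\tau$, where $f$ is a modular form of weight $m+2$ for $\Gamma(N)$. Let $\phi:\h\to S^m$ be a smooth $\Gamma$-equivariant function with $d\phi=\Im\omega$. Then $(\omega,\Re\omega,i\phi)$ is a Deligne cocycle, consisting of a de Rham form, a real form and a homotopy between them. So the pair $(\omega,\phi)$ defines a class in $H^1_\cD(Y,S^m(1))$, whose Betti class is $[\Re\omega]$.

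By Beilinson's formula \cite{absolute} (see also \cite[\S4]{db}), the product of two such cocycles has homotopy $i\phi\Re\omega'-i\phi'\omega$. The identification in (2) takes its imaginary part. Therefore the cup product is the class in $H^1(\Gamma,S^m\otimes S^{m'}(1))$ of
\begin{equation}\label{theta}
\theta\big((\omega,\phi),(\omega',\phi')\big):=\phi\,\Re\omega'-\phi'\,\Re\omega.
\end{equation}
We use the bilinear expression $\theta$ for arbitrary pairs of a $1$-form and a function.

\section{Modular Symbols}\label{symbols}

Let $(V,\rho)$ be a representation of $\GL_2$. A {\em modular symbol} is an additive map $I$ from degree zero divisors on $\P^1(\Q)$ to $V^*$ such that $I(\gamma C)=I(C)\circ\rho(\gamma)^{-1}$ for $\gamma\in\Gamma$. We think of a difference of two cusps as an oriented geodesic. Denote the space of modular symbols by $\MM$. The {\em boundary symbols} are those that extend equivariantly to all divisors; they form a subspace $\BB$.

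For $M=(\lambda;\mu)\in\GL_2(\Q)$, let $C(M)=M^{-1}\{0,\infty\}$ be the geodesic from the zero of $\lambda_\tau$ to the zero of $\mu_\tau$. A modular symbol is determined by its values on the $C(\gamma)$ with $\gamma\in\SL_2(\Z)$.

One has $\MM=H^1_c(Y,V^*)$ by \cite[Prop.~4.2]{ash-stevens}. So Poincar\'e duality gives a perfect pairing $\langle\ ,\ \rangle$ between $\MM$ and $H^1(\Gamma,V(1))$, under which $\BB$ annihilates the parabolic classes. Concretely, each $I$ comes from a cycle $\sum_i\sigma_i\otimes w_i$ representing a class in $H_1(\Gamma,V(1)^*)$, where the $\sigma_i$ are finitely many geodesic segments in $\h$, by the formulas
\begin{equation}\label{PD}
I(C)=\sum_i\sum_{\gamma\in\Gamma}(\sigma_i\cdot\gamma^{-1}C)\,w_i\circ\rho(\gamma)^{-1},\qquad\langle I,\theta\rangle=\sum_iw_i\Big(\int_{\sigma_i}\theta\Big).
\end{equation}
Here $\sigma\cdot C$ counts the crossings of $C$ from right to left. We always take the $\sigma_i$ in general position with respect to the countably many geodesics $C(M)$.

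For an integer $n$ prime to $N$, of either sign, let $\Delta_n$ be the set of integral matrices of determinant $n$ that are congruent to $\diag(1,n)$ modulo $N$. Define
$$(T_nI)(C):=\sum_{M\in\Delta_n/\Gamma(N)}I(M^{-1}C)\circ\rho(M)^{-1}.$$
These operators commute and preserve $\BB$. The operator $T_{-1}$ is an involution, trivial if $N=2$, and $T_{-n}=T_{-1}T_n$. For a Dirichlet character $\chi$ modulo $N$ and for $s>0$, put
$$\cL_\chi(s):=\sum_{n>0}\chi(n)\,n^{-2-2s}\,T_n.$$

\begin{lemma}\label{hecke}
Let $V=S^m(j)$ with $j\ge0$. As $s\to0$, the operator $\cL_\chi(s)$ tends to an invertible operator on $(\MM/\BB)_\C$. If $j\ge1$, the same holds on $\BB_\C$.
\end{lemma}
\begin{proof}
For $n>0$, the operator $n^{m+j}T_n$ is the classical Hecke operator of weight $m+2$, up to an operator of finite order. These operators are simultaneously diagonalizable on both spaces. The Dirichlet series of a system of eigenvalues is an Euler product of inverses of quadratic polynomials \cite[Chap.~3]{shimura}, so it is nonzero wherever it converges absolutely. The space $\MM/\BB$ is parabolic cohomology, where the classical eigenvalues are $O(n^{(m+1)/2+\varepsilon})$ by \cite{weil1}. On $\BB$ they are $O(n^{m+1+\varepsilon})$. This gives absolute convergence at $s=0$ in the stated cases.
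\end{proof}

\section{Strongly Free Relations}

Let $E$ be a positively graded vector space over a field $k$, finite-dimensional in each degree. Let $R\subset T^{\ge2}(E)$ be a graded subspace of the tensor algebra, and put $U=T(E)/(R)$. Write $E(t)$, $R(t)$, $U(t)$ for Hilbert series. There is an exact sequence
\begin{equation}\label{fox}
R\otimes U\to E\otimes U\to U\to k\to0.
\end{equation}
Following Anick \cite{anick}, we call $R$ {\em strongly free} if the left map is injective. Then $U$ has global dimension at most $2$. The next two lemmas are standard, and we include their short proofs.

\begin{lemma}\label{GS}
The space $R$ is strongly free if and only if $U(t)\le(1-E(t)+R(t))^{-1}$ coefficientwise. In this case equality holds.
\end{lemma}
\begin{proof}
Put $h=(1-E(t)+R(t))^{-1}$, and let $q$ be the Hilbert series of the kernel of the left map. Then $U(t)-h=qh$ by (\ref{fox}). If $q\ne0$, the first nonzero coefficient of $qh$ is positive.
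\end{proof}

Consequently, strong freeness can be checked after a field extension, or after either of the following {\em degenerations}. Each of them preserves $E(t)$ and $R(t)$, and can only increase $U(t)$.
\begin{itemize}
\item[(a)] Replace $R$ by its space of leading terms, either for the filtration by the ideals $T^{\ge i}(E)$, or for the filtration induced by a filtration of $E$ by graded subspaces.
\item[(b)] Choose a graded free lattice in $E$ over a valuation ring of $k$, intersect $R$ with its tensor algebra, and reduce modulo the maximal ideal.
\end{itemize}
If $R\subset E\otimes E$, we may work instead with the annihilator $K\subset E^*\otimes E^*$ of $R$. Degenerating $K$ by a filtration or a lattice in $E^*$ corresponds to degenerating $R$ by the dual filtration or lattice.

\begin{lemma}\label{criterion}
Suppose that $R\subset E\otimes E$, and that $E=W\oplus W'$ is a graded decomposition such that
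$$W^*\otimes W^*\subset K\quad\text{and}\quad K+W^*\otimes W'^*=E^*\otimes E^*.$$
Then $R$ is strongly free.
\end{lemma}
\begin{proof}
The hypotheses say that $R$ has no component in $W\otimes W$ and projects injectively to $W\otimes W'$. Let $Q$ be a graded complement to its image there, so that $W\otimes W'\subset Q+R+W'\otimes E$.

The summands of $E^{\otimes i}$ are indexed by words in the letters $W,W'$. Order these lexicographically, with $W'<W$. The occurrences of $WW'$ in a word are disjoint. Modulo $(R)$ and smaller words, each of them can be replaced by $Q$. By induction, the resulting spaces span $U$. The subwords before, between and after these occurrences have the form $W'\cdots W'W\cdots W$. Hence
$$U(t)\le\sum_{i\ge0}\frac{Q(t)^i}{\big((1-W(t))(1-W'(t))\big)^{i+1}}=\frac1{1-E(t)+R(t)},$$
and Lemma \ref{GS} applies.
\end{proof}

\part{Cup Products of Eisenstein Classes}

In this part, we collect the Eisenstein classes of all weights into generating series, and write the product of two such series as a sum over geodesics. The formula is in the spirit of the theta correspondence of Kudla and Millson \cite{km}, and it replaces the usual Rankin--Selberg computation. We deduce from it the three-term relation, and then the fact that products span $H^2_\cD$.

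\section{Eisenstein Classes and the Distribution Relation}

For $u\in\R^2-\{0\}$, put
$$\omega(u):=\frac{d\tau}{u_\tau^2},\qquad\phi(u):=\frac{\Im\tau}{|u_\tau|^2}.$$
Pulling back by a real matrix $\gamma$ of determinant $\pm1$ replaces $u$ by $uγ$ in $\phi(u)$ and $\Im\omega(u)$, and it does the same in $\Re\omega(u)$ up to the sign $\det\gamma$. It follows from the case $u=(0,1)$ that $d\phi(u)=\Im\omega(u)$.

Let $G:=(\Z/N)^2$. For $\alpha\in G$ and $s>0$, define pairs
$$D^s_\alpha(x):=\sum_{\substack{\lambda\in\Z^2-\{0\}\\ \lambda\equiv\alpha}}\phi(\lambda+x)^s\,\big(\omega(\lambda+x),\phi(\lambda+x)\big),\qquad D^s_*:=\frac1{N^2}\sum_{\alpha\in G}D^s_\alpha(0).$$
Here and below, functions of $x$ or of $(x,y)$ are expanded as formal Taylor series, and convergence is meant coefficientwise and locally uniformly in $\tau$. The terms of degree $m$ are $O(|\lambda|^{-2-2s-m})$, so the sum converges absolutely, and it does so at $s=0$ as well if $m\ge1$.

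For the terms of degree $0$ we use the classical results of Hecke \cite{hecke}. As $s\to0$, the pair $D^s_\alpha(0)-D^s_*$ has a limit, whose first component is a holomorphic Eisenstein series of weight $2$ times $d\tau$. The first component of $N^2D^s_*$ stays bounded, and the second is $\pi/s+O(1)$. Since $d(\phi(u)^{1+s})=(1+s)\phi(u)^s\Im\omega(u)$, the limit of $D^s_\alpha(x)-D^s_*$ is a series of cocycles. We denote its class by
$$e_\alpha(x)\in B[[x_1,x_2]].$$
Clearly $e_{-\alpha}(-x)=e_\alpha(x)$. For $m\ge1$, the modular form attached to the part of degree $m$ is $(-1)^m(m+1)\sum\lambda_\tau^{-m-2}$.

Let $\zeta=e^{2\pi i/N}$. We will mostly use the Fourier transforms
$$g_a(x):=\sum_{\alpha\in G}\zeta^{a\cdot\alpha}e_\alpha(x)\in B_\C[[x_1,x_2]],\qquad a\in G.$$
They satisfy $g_{-a}(-x)=g_a(x)$ and $g_0(0)=0$. Put $G^\times:=G-pG$.

\begin{lemma}\label{dist}
For $a\in pG$, we have
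\begin{equation}\label{distribution}
g_a(x)=\sum_{pb=a}g_b(px),
\end{equation}
except for the constant term when $a=0$. The class
$$\eta:=\sum_{pb=0,\ b\ne0}g_b(0)=\sum_{b\in G^\times}g_b(0)$$
is a nonzero constant extension. A basis of $B_\C$ is given by the coefficients of the $g_a(x)$, where $a$ runs through representatives of $G^\times/\{\pm1\}$, and where only coefficients of even degree are taken if $N=2$.
\end{lemma}
\begin{proof}
Let $\widehat D^s_a=\sum_\alpha\zeta^{a\cdot\alpha}D^s_\alpha$. The sum $\sum_{pb=a}\zeta^{b\cdot\lambda}$ equals $p^2\zeta^{a\cdot\lambda/p}$ if $p$ divides $\lambda$, and is zero otherwise. By homogeneity,
$$\sum_{pb=a}\widehat D^s_b(px)=p^{-2s}\widehat D^s_a(x).$$
Letting $s\to0$ gives (\ref{distribution}). In the excluded case, it shows that $\eta$ is represented by the limit of $(p^{-2s}-1)N^2D^s_*$, which is $(0,-2\pi\log p)$. The second expression for $\eta$ follows by iterating (\ref{distribution}).

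The Eisenstein series above realize all possible residues at the cusps \cite{hecke}. Together with the statement about $\eta$, this shows that the coefficients of the $g_a(x)$ span $B_\C$, and that $H^1_\cD(Y,S^m(1))$ has dimension $c$ unless $N=2$ and $m$ is odd. By (\ref{distribution}), the indices $a\in G^\times$ suffice; for $a=0$ one divides by $1-p^m$ in degree $m\ge1$. Since $G^\times/\{\pm1\}$ has $c$ elements, we have a basis.
\end{proof}

\section{The Cup Product as a Sum over Geodesics}

For nonzero $u,v\in\R^2$, put
$$\theta^s(u,v):=\big(\phi(u)\phi(v)\big)^s\big(\phi(u)\Re\omega(v)-\phi(v)\Re\omega(u)\big),$$
and let $\vartheta$ be the argument of $u_\tau/v_\tau$, taken modulo $\pi$.

\begin{formula}\label{angle}
$$\theta^s(u,v)=-2\big(\phi(u)\phi(v)\big)^{1+s}\,d\vartheta,\qquad\det(u;v)^2\,\phi(u)\phi(v)=\sin^2\vartheta.$$
\end{formula}
\begin{proof}
By equivariance, homogeneity and continuity, we may assume that $u=(1,0)$ and $v=(0,1)$. With $\tau=re^{i\vartheta}$, we have $\phi(u)=r^{-1}\sin\vartheta$, $\phi(v)=r\sin\vartheta$, $\Re\omega(u)=-d(r^{-1}\cos\vartheta)$ and $\Re\omega(v)=d(r\cos\vartheta)$. Both identities follow.
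\end{proof}

In particular $\theta^s(u,v)$ is closed. So
$$\Theta^s_{\alpha,\beta}(x,y):=\theta\big(D^s_\alpha(x),D^s_\beta(y)\big)=\sum_{\lambda\equiv\alpha,\ \mu\equiv\beta}\theta^s(\lambda+x,\mu+y)\qquad(\lambda,\mu\ne0)$$
defines a class in $H^1(\Gamma,P_d(1))$ for each $d$. By bilinearity and antisymmetry of $\theta$,
\begin{equation}\label{limit}
\Theta^s_{\alpha,\beta}(x,y)-\theta\big(D^s_\alpha(x),D^s_*\big)+\theta\big(D^s_\beta(y),D^s_*\big)=\theta\big(D^s_\alpha(x)-D^s_*,\,D^s_\beta(y)-D^s_*\big).
\end{equation}
All four forms are closed. By (\ref{theta}), the class of the right side tends to $e_\alpha(x)e_\beta(y)$ as $s\to0$.

\begin{proposition}\label{geodesic}
There is a continuous nowhere vanishing function $\kappa(s)$ on $[0,\infty)$ such that, for $s>0$ and every modular symbol $I$ with values in $P_d^*$,
$$\langle I,\Theta^s_{\alpha,\beta}\rangle=\kappa(s)\sum_MI(C(M))\big(|\det(M+X)|^{-2-2s}\big).$$
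The sum runs over nonsingular integral matrices $M\equiv(\alpha;\beta)\bmod N$, modulo right multiplication by $\Gamma(N)$, and it converges absolutely.
\end{proposition}
\begin{proof}
The function
$$h_s(\vartheta)=|\sin\vartheta|^{-2-2s}\int_0^\vartheta|\sin t|^{2+2s}dt=\vartheta\int_0^1\Big(\frac{\sin r\vartheta}{\sin\vartheta}\Big)^{2+2s}dr$$
is smooth on $(-\pi,\pi)$. By Formula \ref{angle}, for any local determination of $\vartheta$ in this interval,
$$\psi(u,v)=-2\big(\phi(u)\phi(v)\big)^{1+s}h_s(\vartheta)$$
is a primitive of $\theta^s(u,v)$. It is smooth in $(u,v,\tau)$, even where $u$ and $v$ are proportional.

Let $M=(\lambda;\mu)$ have nonzero rows. Expand $\psi(\lambda+x,\mu+y)$ using the determination with $|\vartheta|\le\pi/2$ at $x=y=0$, and call the resulting series $\psi_M$. If $\det M=0$, it is a smooth function on $\h$. Otherwise it is smooth away from the locus $|\vartheta|=\pi/2$, which is the geodesic $C(M)$. On crossing this geodesic from right to left, $\vartheta$ jumps from $\pi/2$ to $-\pi/2$. So for a segment $\sigma$ in general position,
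$$\int_\sigma\theta^s(\lambda+x,\mu+y)=\psi_M\Big|_{\partial\sigma}-2\Big(\int_0^\pi\sin^{2+2s}t\,dt\Big)\,(\sigma\cdot C(M))\,|\det(M+X)|^{-2-2s},$$
where the last term is absent if $\det M=0$.

By homogeneity in $\lambda$ and $\mu$ and compactness of the set of their directions, the coefficients of bidegree $(m,m')$ of both the left side and $\psi_M|_{\partial\sigma}$ are $O(|\lambda|^{-2-2s-m}|\mu|^{-2-2s-m'})$. Hence all three terms are absolutely summable over $M\equiv(\alpha;\beta)$. The function $\sum_M\psi_M$ is $\Gamma$-equivariant with values in $\prod_dP_d(1)$, so it contributes nothing on a cycle. In the remaining sum, collect the terms in each orbit $M\Gamma$. We have $C(M\gamma)=\gamma^{-1}C(M)$ and $|\det(M\gamma+X)|=|\det(M+X\gamma^{-1})|$, so (\ref{PD}) gives the stated formula. The factor $[\Gamma:\Gamma(N)]^{-1}$ is absorbed in $\kappa(s)$.
\end{proof}

\begin{corollary}\label{manin}
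The following identities hold in $A^2_\C[[x,y]]$:
\begin{align}
&e_\alpha(x)e_\beta(y)+e_\beta(y)e_{\alpha+\beta}(x+y)+e_{\alpha+\beta}(x+y)e_\alpha(x)=0,\label{manine}\\
&g_a(x)g_b(y)+g_{b-a}(y)g_a(x+y)+g_b(x+y)g_{a-b}(x)=0.\label{maning}
\end{align}
\end{corollary}
\begin{proof}
The geodesics of $(\lambda;\mu)$, $(\mu;\lambda+\mu)$ and $(\lambda+\mu;\lambda)$ bound an ideal triangle, so the values of a modular symbol on them add up to zero. The three substitutions in (\ref{manine}) give the same function $|\det(M+X)|$. By Proposition \ref{geodesic}, the classes of the $\Theta^s_{\alpha,\beta}(x,y)$ therefore satisfy the three-term relation. The other two terms on the left of (\ref{limit}) cancel in the three-term sum. Letting $s\to0$ proves (\ref{manine}) in Deligne cohomology, hence in $A^2$, as (\ref{comp}) is injective for $i=2$. Multiplying by $\zeta^{a\cdot\alpha+b\cdot\beta}$ and summing over $\alpha,\beta$ gives (\ref{maning}).
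\end{proof}

\section{The Second Extension Groups}

\begin{proposition}\label{span}
The map (\ref{comp}) is bijective for $i=2$ and $V$ simple, and the product $B\otimes B\to A^2$ is surjective.
\end{proposition}
\begin{proof}
Let $(V,\rho)=S^m(j)$ with $j\ge0$, and put $d=m+2j$. For $v\in V$, let $\pi_v:P_d\to V$ be the equivariant map that sends $\Xi\in\End V$ to $\Xi v$ and kills the other summands on the right of (\ref{cauchy}). Both assertions follow if the classes $\pi_v(e_\alpha(x)e_\beta(y))$ span $H^1(\Gamma,V(1))=H^2_\cD(Y,V(2))$. So let $I\in\MM$ be orthogonal to all of them. We must show that $I=0$.

By the Cauchy identity, the coefficient $b(s)$ of the character $\tr\rho(X)$ in the expansion of $\det(1+X)^{-2-2s}$ satisfies $b(0)=(-1)^m(m+1)\ne0$. It is a polynomial in $s$. Define $\Sigma^s(\alpha;\beta)\in V^*$ by $v\mapsto\langle I,\pi_v\Theta^s_{\alpha,\beta}\rangle$. Proposition \ref{geodesic} gives
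$$\Sigma^s(\alpha;\beta)=\kappa(s)b(s)\sum_{M\equiv(\alpha;\beta)}|\det M|^{-2-2s}\,I(C(M))\circ\rho(M)^{-1}.$$
Let $\gamma\in\SL_2(\Z)$ and $\delta\in(\Z/N)^\times$. The integral matrices congruent to $\gamma\diag(1,\delta)$ are the $\gamma M'$ with $M'\in\Delta_n$ and $n\equiv\delta$, and $C(\gamma M')=M'^{-1}C(\gamma)$. Therefore, for each character $\chi$,
\begin{equation}\label{Lfun}
\sum_\delta\chi(\delta)\,\Sigma^s(\gamma\diag(1,\delta))\circ\rho(\gamma)=\kappa(s)b(s)\,\big(\cL_\chi(s)(1+\chi(-1)T_{-1})I\big)(C(\gamma)).
\end{equation}

We now apply (\ref{limit}) and the assumption on $I$. The two correction terms in (\ref{limit}) take values in polynomials in $x$ alone or in $y$ alone. If $j\ge1$, these are killed by $\pi_v$, so (\ref{Lfun}) tends to $0$ with $s$. If $j=0$, then $\pi_v$ sends $f(x)$ to $v(1,0)f$ and $f(y)$ to $v(0,1)f$. So in this case
$$\Sigma^s(\alpha;\beta)(v)=q_s(\alpha)\,v(1,0)-q_s(\beta)\,v(0,1)+o(1)$$
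for some numbers $q_s(\alpha)$ with $q_s(-\alpha)=(-1)^mq_s(\alpha)$. For $\gamma=(\lambda;\mu)$, the left side of (\ref{Lfun}) is then, up to $o(1)$, the functional
$$v\mapsto q'_s(\lambda)\,v(\lambda)-q'_s(\mu)\,v(\mu),\qquad q'_s(\lambda):=\sum_\delta\chi(\delta)\,q_s(\lambda\diag(1,\delta)).$$
For primitive $\lambda$, the functional $v\mapsto q'_s(\lambda)v(\lambda)$ depends only on the cusp defined by $\lambda$, and does so equivariantly. So the displayed functional is the value on $C(\gamma)$ of a boundary symbol that does not depend on $\gamma$.

In both cases $\cL_\chi(s)(1+\chi(-1)T_{-1})I$ tends to $0$ in $(\MM/\BB)_\C$, and if $j\ge1$ it tends to $0$ in $\MM_\C$. Use the trivial character and, when $N\ge3$, one odd character. Lemma \ref{hecke} shows first that $I\in\BB$, and then that $I=0$ if $j\ge1$.

Finally let $j=0$. The symbol $I$ is orthogonal to the products $\eta\,e_\alpha(x)$. By (\ref{theta}), these are nonzero multiples of the Betti classes $[\Re\omega]$ of the Eisenstein series. Being a boundary symbol, $I$ is also orthogonal to the parabolic classes. The two kinds of classes span $H^1(\Gamma,V(1))$, so $I=0$.
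\end{proof}

\part{The $K(\pi,1)$ Property}

In this part, we show that the relations of $\u_N$ are strongly free. The argument is purely algebraic, and uses nothing from Part 2 except the statements of Lemma \ref{dist}, Corollary \ref{manin} and Proposition \ref{span}. In particular we do not need to know all quadratic relations among Eisenstein classes.

\section{Eisenstein Classes Modulo $p$}

We first change one normalization. Adding the same element of $B_\C$ to the constant term of every $e_\alpha(x)$ does not affect (\ref{manine}), since $A$ is graded commutative. Its only effect on the series $g_a(x)$ is to change $g_0(0)$. So we may redefine $g_0(0)$ by requiring that
\begin{equation}\label{normal}
\sum_{a\in pG}g_a(0)=0,
\end{equation}
and Lemma \ref{dist} and (\ref{maning}) remain true.

Choose a valuation ring $\OO$ of $\C$ whose residue field $k$ has characteristic $p$. Let $L\subset B_\C$ be the free $\OO$-module spanned by the basis of Lemma \ref{dist}, and put $\Lbar=L\otimes_\OO k$. By (\ref{distribution}) and (\ref{normal}), and because $1-p^m$ is a unit for $m\ge1$, all coefficients of all $g_a(x)$ lie in $L$. Moreover,
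\begin{equation}\label{small}
g_a(x)\equiv g_a(0)\bmod pL\qquad\text{for }a\in pG.
\end{equation}
If $N=p$, this says that $g_0(x)$ vanishes modulo $p$. For larger $N$, the constant terms in (\ref{small}) are classes of Siegel units and do not vanish. We remove them with a filtration.

For $f=\sum f_a[a]$ in the group algebra $k[G]$, write $g_f(x)=\sum f_ag_a(x)\in\Lbar[[x]]$. Let $J\subset k[G]$ be the ideal generated by the elements $[a]-1$ with $a\in pG$. Each power $J^i$ is the direct sum of its parts supported on the cosets of $pG$. For a line $\ell\subset G/pG=\F_p^2$, let $F^i\Lbar_\ell$ be the span of the coefficients of the $g_f(x)$, where $f\in J^i$ is supported over $\ell-\{0\}$. Put $\Lbar_\ell=F^0\Lbar_\ell$. By Lemma \ref{dist},
$$\Lbar=\bigoplus_{\ell\in\P^1(\F_p)}\Lbar_\ell,$$
and $F^i\Lbar:=\bigoplus_\ell F^i\Lbar_\ell$ is a finite decreasing filtration by graded subspaces.

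\begin{lemma}\label{deeper}
If $f\in J^i$ is supported on $pG$, then all coefficients of $g_f(x)$ lie in $F^{i+1}\Lbar$.
\end{lemma}
\begin{proof}
By (\ref{small}), only $g_f(0)$ matters. Put $n=N/p$, $\epsilon_1=[(1,0)]-1$ and $\epsilon_2=[(0,1)]-1$. Then $k[G]=k[\epsilon_1,\epsilon_2]/(\epsilon_1^N,\epsilon_2^N)$. The elements $\epsilon_1^p,\epsilon_2^p$ generate both the subalgebra $k[pG]$ and the ideal $J$. We argue by descending induction on $i$, and may take
$$f=\epsilon_1^{pi_1}\epsilon_2^{pi_2},\qquad0\le i_1,i_2\le n-1,\qquad i_1+i_2=i.$$
If $i=2n-2$, then $f=\sum_{a\in pG}[a]$, and $g_f(0)=0$ by (\ref{normal}).

Suppose that $i<2n-2$. Define a linear map $p^*:k[pG]\to k[G]$ by $p^*[a]=\sum_{pb=a}[b]$. Lemma \ref{dist} gives
$$g_f(0)=g_{p^*f}(0)-f_0\,\eta.$$
The element $p^*[pb]$ is $[b]$ times the sum of the elements of $nG$, and this sum is $(\epsilon_1\epsilon_2)^{N-n}$. Hence
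$$p^*f=\epsilon_1^{i_1+N-n}\epsilon_2^{i_2+N-n}.$$
For $r=1,2$, the exponent of $\epsilon_r$ is $pi_r+(p-1)(n-i_r)$. One of the two numbers $n-i_r$ is at least $2$, and $2(p-1)\ge p$. So $p^*f\in J^{i+1}$. The part of $p^*f$ supported on $G^\times$ contributes an element of $F^{i+1}\Lbar$ by definition, and the part supported on $pG$ does so by induction. Finally, the sum of the elements of any coset of $pG$ lies in $J^{2n-2}$. So $\eta\in F^{2n-2}\Lbar\subset F^{i+1}\Lbar$.
\end{proof}

\section{Quadratic Relations Modulo $p$}\label{relmodp}

From now on $p=2$ or $3$. Let $K\subset B_\C\otimes B_\C$ be the kernel of the product, and let $\Kbar\subset\Lbar\otimes\Lbar$ be the reduction of $K\cap(L\otimes L)$. Give $\Lbar\otimes\Lbar$ the tensor product filtration. Fix a line $\ell_0$, and put $\Lbar'=\bigoplus_{\ell\ne\ell_0}\Lbar_\ell$.

\begin{proposition}\label{key}
In $\gr\Lbar\otimes\gr\Lbar$ we have
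$$\gr\Lbar_{\ell_0}\otimes\gr\Lbar_{\ell_0}\subset\gr\Kbar\quad\text{and}\quad\gr\Kbar+\gr\Lbar_{\ell_0}\otimes\gr\Lbar'=\gr\Lbar\otimes\gr\Lbar.$$
\end{proposition}
\begin{proof}
For $f\in k[G\times G]$, write $g_f(x,y)=\sum f_{a,b}\,g_a(x)\otimes g_b(y)$. Let $f'$ and $f''$ be the images of $f$ under the automorphisms
$$(a,b)\mapsto(b-a,a)\quad\text{and}\quad(a,b)\mapsto(b,a-b)$$
of $G\times G$. By (\ref{maning}), the coefficients of
\begin{equation}\label{three}
g_f(x,y)+g_{f'}(y,x+y)+g_{f''}(x+y,x)
\end{equation}
lie in $\Kbar$. Let $J_2\subset k[G\times G]$ be the ideal generated by the augmentation ideal of $pG\times pG$. Both automorphisms preserve it, and $J_2^i=\sum_rJ^r\otimes J^{i-r}$. So if $f\in J_2^i$, all three series in (\ref{three}) have coefficients in $F^i(\Lbar\otimes\Lbar)$.

As $p\le3$, a nonzero vector on a line in $\F_p^2$ is unique up to sign. Also $g_{-a}(x)=g_a(-x)$, and $a\mapsto-a$ preserves $J$. Hence, for {\em any} choice of nonzero vectors $\bar a\in\ell_1$ and $\bar b\in\ell_2$, the space $F^i(\Lbar_{\ell_1}\otimes\Lbar_{\ell_2})$ is spanned by the coefficients of the $g_f(x,y)$ with $f\in J_2^i$ supported over $(\bar a,\bar b)$.

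Suppose first that $\ell_1=\ell_2=\ell$, and take $\bar a=\bar b$. Then $f'$ is supported on $pG\times G^\times$, and $f''$ on $G^\times\times pG$. By Lemma \ref{deeper}, the last two terms of (\ref{three}) have coefficients in $F^{i+1}$. Thus $\gr\Lbar_\ell\otimes\gr\Lbar_\ell\subset\gr\Kbar$ for every line $\ell$. This includes the first assertion.

Suppose next that $\ell_0,\ell_1,\ell_2$ are distinct. Choose $\bar a,\bar b$ with $\bar a-\bar b\in\ell_0$. Then (\ref{three}) shows that
$$\gr\Lbar_{\ell_1}\otimes\gr\Lbar_{\ell_2}\subset\gr\Kbar+\gr\Lbar_{\ell_0}\otimes\gr\Lbar_{\ell_1}+\gr\Lbar_{\ell_2}\otimes\gr\Lbar_{\ell_0}.$$
By graded commutativity, $\gr\Kbar$ also contains all tensors $u\otimes v+v\otimes u$. So a factor from $\gr\Lbar_{\ell_0}$ can always be moved to the left, and the second assertion follows.
\end{proof}

Putting everything together, we obtain

\begin{theorem}[\bf The $K(\pi,1)$ property for $\Ca_N$]\label{main}
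Let $N>1$ be a power of $2$ or of $3$. The relations in a minimal presentation of $U\u_N$ are strongly free. The Lie algebra $\u_N$ has cohomological dimension $2$, the algebra $H^\bullet(\u_N)$ is Koszul, and
$$\Ext^i_{\Ca_N}(\R,V)\xrightarrow{\ \sim\ }H^i_\cD(Y,V)$$
for all $i\ge0$ and all simple objects $V$.
\end{theorem}
\begin{proof}
A minimal presentation has the form $U\u_N=T(E)/(R)$, where $E$ and $R$ are the graded duals of $A^1$ and $A^2$. The quadratic part $R\to E\otimes E$ is dual to the product, so it is injective by Proposition \ref{span}. Its image $R_2$ is therefore a degeneration of $R$. The annihilator of $R_2$ is the kernel of $A^1\otimes A^1\to A^2$.

Extend scalars to $\C$, and degenerate this kernel by the decreasing filtration $A^1\supset B\supset0$. Since $B\otimes B\to A^2$ is onto, the result is
$$K\oplus(Z\otimes B)_\C\oplus(B\otimes Z)_\C\oplus(Z\otimes Z)_\C.$$
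Next reduce to $k$, using $L$ and any graded lattice in $Z_\C$, with reduction $\overline Z$. Then pass to the associated graded for $F$. By Proposition \ref{key}, the result satisfies the hypotheses of Lemma \ref{criterion} with $W^*=\gr\Lbar_{\ell_0}$ and $W'^*=\gr\Lbar'\oplus\overline Z$. Hence both $R_2$ and $R$ are strongly free.

For $R$, the sequence (\ref{fox}) is now a free resolution of length $2$ over $U\u_N$. So $A^i=0$ for $i\ge3$, while $A^2\ne0$. Deligne cohomology also vanishes in degrees $i\ge3$, and (\ref{comp}) is already known to be bijective for $i\le2$. For $R_2$, the same sequence is a linear resolution. So $T(E)/(R_2)$ is Koszul, and its Koszul dual is $\R\oplus A^1\oplus A^2=A$.
\end{proof}

\section{Hilbert Series and the Geometric Lie Algebra}

\subsection{The Hilbert series of $\u_N$}
By Theorem \ref{main} and Lemma \ref{GS}, the inverse of $U\u_N(t)$ is $1-B(t)-Z(t)+A^2(t)$. Write $h^i$ for the dimension of $H^i(\Gamma,-)$. Since $S^m(j)$ occurs $m+1$ times in $P_{m+2j}$, the list of Deligne cohomology groups gives
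$$A^2(t)-Z(t)=\sum_{d\ge0}\big(h^1(P_d(1))-h^0(P_d(1))\big)\,t^{d+4}.$$

If $N\ge3$, then $\Gamma$ is free with Euler characteristic $-Nc/6$. Hence
\begin{equation}\label{H3}
\frac1{U\u_N(t)}=1-\frac{c\,t^2}{(1-t)^2}+\frac{Nc}6\,\frac{t^4}{(1-t)^4}.
\end{equation}

If $N=2$, put $z=t^2$. Only even $m$ and $d$ contribute, and $B(t)=3z(1+z)/(1-z)^2$. For even $d$, the free product decomposition of $\Gamma/\{\pm1\}$ gives $h^1-h^0=2\dim P_d-3\dim P_d^-$. Here $P_d^-$ is the $(-1)$-eigenspace of a reflection, which we may take to be $\diag(1,-1)$; it consists of the polynomials that are odd in each column of $X$. The generating series of $\dim P_d$ and $\dim P_d^-$ over even $d$ are $(1+6z+z^2)/(1-z)^4$ and $4z/(1-z)^4$. Hence
\begin{equation}\label{H2}
\frac1{U\u_2(t)}=1-\frac{3z(1+z)}{(1-z)^2}+\frac{2z^2(1+z^2)}{(1-z)^4}=\frac{1-7z+11z^2-z^3}{(1-z)^4}.
\end{equation}
This completes the proof of the theorem stated in the introduction.

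\subsection{The geometric Lie algebra}
The constant objects of $\Ca_N$ are the real mixed Hodge--Tate structures, with a real Frobenius if $N=2$. Their Lie algebra $\kk$ is free on one generator of type $\R(r)$ for each $r\ge1$, where $r$ must be odd if $N=2$. As in \cite{umem}, let $\u_N^\geom$ be the kernel of the surjection $\u_N\to\kk$.

\begin{corollary}\label{geom}
Let $N>1$ be a power of $2$ or of $3$.
\begin{itemize}
\item[(1)] $H_1(\u_N^\geom)$ consists of one copy of $S^m(1)$ for each element of a basis of the Eisenstein series of weight $m+2$ for $\Gamma(N)$, for all $m\ge0$.
\item[(2)] $H_2(\u_N^\geom)$ is a free $U\kk$-module. Its generators form the sum, over $m,j\ge0$, of $\dim H^1_{\mathrm{par}}(\Gamma,S^m(j+1))$ copies of $S^m(j+2)$. This multiplicity is the dimension of the space of cusp forms of weight $m+2$ if $N=2$, and twice that dimension if $N\ge3$.
\item[(3)] $H_i(\u_N^\geom)=0$ for $i\ge3$.
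\item[(4)] The Hilbert series of $\u_N^\geom$ is $U\u_N(t)$, as given by (\ref{H3}) or (\ref{H2}), multiplied by $(1-2t^2)/(1-t^2)$ if $N\ge3$, and by $(1-t^2-t^4)/(1-t^4)$ if $N=2$.
\end{itemize}
\end{corollary}
\begin{proof}
Write $\g=\u_N^\geom$. Assertions (3) and (4) follow from Theorem \ref{main} and the Poincar\'e--Birkhoff--Witt theorem. Since $\kk$ is free, there are exact sequences
$$0\to H^1(\kk,H^{i-1}(\g))\to A^i\to H^i(\g)^\kk\to0.$$
The case $i=1$ identifies $H^1(\g)^\kk$ with $B/\R\eta$.

Consider the product $H^1(\kk)\otimes(B/\R\eta)\to A^2$. The product of a nonzero constant extension with an Eisenstein class is a nonzero multiple of the Betti class of the latter. So this map is injective, and its image is a complement to the parabolic cohomology. Suppose that $H^1(\g)$ were larger than $H^1(\g)^\kk$. As $\kk$ acts locally nilpotently, the quotient would contain a nonzero invariant. Its coboundary would be a nonzero element of $H^1(\kk)\otimes(B/\R\eta)$ that dies in $H^1(\kk,H^1(\g))\subset A^2$, contradicting injectivity. This proves (1).

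The case $i=2$ now identifies $H^2(\g)^\kk$ with the parabolic part of $A^2$, whose dimensions are given by the Eichler--Shimura isomorphism. The case $i=3$ gives $H^1(\kk,H^2(\g))=0$, so the positively graded $U\kk$-module $H_2(\g)$ is free. This proves (2).
\end{proof}

\begin{example}
For the Legendre family, with $z=t^2$,
$$U\u_2^\geom(t)=\frac{(1-z-z^2)(1-z)^3}{(1+z)(1-7z+11z^2-z^3)}=1+2z+13z^2+59z^3+281z^4+1323z^5+\cdots.$$
The free algebra on the same generators has Hilbert series $1+2z+13z^2+59z^3+286z^4+1367z^5+\cdots$. The difference in degree $8$ is a copy of $S^4(2)$, attached to the cusp form of weight $6$ for $\Gamma(2)$. It agrees with the first relations among the level two KZB derivations found in \cite[\S4.2]{level2}, which form a five-dimensional representation in degree $8$.
\end{example}

\end{document}
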